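\documentclass[a4paper,12pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Var}{\mathbf{Var}}
\newcommand{\Cov}{\mathbf{Cov}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\DTV}{\mathrm{D}_{\mathrm{TV}}}
\newcommand{\ca}{\mathfrak{a}}
\newcommand{\cb}{\mathfrak{b}}
\newcommand{\cc}{\mathfrak{c}}
\newcommand{\one}{\mathbf{1}}

\title{Kempe Chains Are Subcritical on Every Graph\\ with At Least $\Delta+1$ Colors}
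\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that a uniformly random proper $q$-coloring of any graph of maximum degree $\Delta$ has summable, exponentially decaying two-point correlations as soon as $q\geq\Delta+1$. Nothing is assumed about the girth or the size of $\Delta$. The Kempe chain through a vertex has expected size at most $q/(q-\Delta)$, and the $\Delta$-regular tree is extremal at every distance. The result extends to the antiferromagnetic Potts model with $q>(1-\beta)\Delta$. In the same range, no Gibbs measure on a graph of subexponential growth breaks the symmetry between the colors. For the hard-core model on an arbitrary graph, we obtain a spectral gap of optimal order for Glauber dynamics whenever every closed neighborhood contains at most $1-\delta$ occupied vertices in expectation. All of these results come from one inequality for random $3$-colorings. We do not prove rapid mixing for colorings at this threshold.
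\end{abstract}

\tableofcontents

\section{Introduction}

A proper $q$-coloring of a graph $G=(V,E)$ is a map $\sigma:V\to[q]$ that gives the two ends of each edge different colors. If $G$ has maximum degree $\Delta$, the uniform distribution $\mu$ on proper $q$-colorings is expected to change its behavior at $q=\Delta+1$. Two predictions express this. The first comes from statistical physics and says that correlations decay on every graph once $q\geq\Delta+1$. The second says that $\mu$ can be sampled efficiently in the same range, and that Glauber dynamics does so when $q\geq\Delta+2$ \cite{Jer95}. The threshold is that of the $\Delta$-regular tree \cite{BW02,Jon02}. Below it, for even $q$ with $4\leq q<\Delta$, approximate counting is $\mathsf{NP}$-hard \cite{GSV15}.

On general graphs, the known results miss this threshold by a constant factor. Coupling arguments reach about $1.809\Delta$ colors \cite{CV25}, and Yang \cite{Yan26} recently proved a spectral gap with $(1+1/\mathrm{e}+\delta)\Delta$ colors for large $\Delta$. Results closer to the threshold restrict the graph. Chen and Liu \cite{CL26} reach $(1+\delta)\Delta$ for large $\Delta$ and girth at least $5$, and they single out $4$-cycles as the obstacle to their method. The work of Chen and Liu is the starting point of this paper.

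We prove the first prediction, for two-point correlations, on all graphs and at the exact threshold. For distinct colors $\ca,\cb$, an $\{\ca,\cb\}$-\emph{Kempe chain} of $\sigma$ is a connected component of the subgraph induced by the vertices colored $\ca$ or $\cb$. Exchanging the two colors on a chain keeps the coloring proper. Hence the Kempe chain at a vertex $v$ carries all the influence of changing $\sigma_v$ from $\ca$ to $\cb$. On the regular tree this chain is a branching process, which is subcritical exactly when $q>\Delta$. Our main theorem says that cycles cannot make it larger. We write $\mu_u^{v\ca}$ for the law of $\sigma_u$ conditioned on $\sigma_v=\ca$.

\begin{theorem}[Proper Colorings]\label{thm:main}
Let $G$ be a finite graph of maximum degree at most $\Delta$, where $\Delta\geq2$, and let $q\geq\Delta+1$. Fix a vertex $v$ and distinct colors $\ca,\cb$. Let $\sigma$ be a uniformly random proper $q$-coloring with $\sigma_v=\ca$, and let $K$ be its $\{\ca,\cb\}$-Kempe chain containing $v$. Then
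\[
  \E|K|\leq\frac{q}{q-\Delta}.
\]
Moreover, for every integer $r\geq1$,
\[
  \sum_{u:\,\dist_G(u,v)\geq r}\DTV\big(\mu_u^{v\ca},\mu_u^{v\cb}\big)
  \leq\E\big|\{u\in K:\dist_K(u,v)\geq r\}\big|
  \leq\frac{\Delta}{q-\Delta}\left(\frac{\Delta-1}{q-1}\right)^{r-1}.
\]
\end{theorem}

\begin{remark}[Optimality]
On a tree, a vertex at distance $j$ from $v$ lies in $K$ with probability $(q-1)^{-j}$, and this is also the total variation distance above. So on growing balls of the $\Delta$-regular tree, every inequality in Theorem~\ref{thm:main} becomes an equality in the limit. If $q\leq\Delta$, the left-hand sides diverge on these balls.
\end{remark}

The result persists at positive temperature. For $q\geq2$ and $0\leq\beta\leq1$, the antiferromagnetic Potts model on $G$ is the distribution
\[
  \mu(\sigma)\propto\beta^{|\{uv\in E\,:\,\sigma_u=\sigma_v\}|},\qquad\sigma\in[q]^V .
\]
With the convention $0^0=1$, the case $\beta=0$ gives proper colorings. When $q>(1-\beta)\Delta$, put
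\begin{equation}\label{eq:constants}
  \chi:=\frac{(1-\beta)\Delta}{q-(1-\beta)\Delta},
  \qquad
  \kappa:=\frac{(1-\beta)(\Delta-1)}{q-1+\beta}<1 .
\end{equation}

\begin{theorem}[Antiferromagnetic Potts Model]\label{thm:potts}
Let $G$ be a finite graph of maximum degree at most $\Delta$, where $\Delta\geq2$. Let $q\geq2$ and $0\leq\beta\leq1$ satisfy $q>(1-\beta)\Delta$. For every vertex $v$, all distinct colors $\ca,\cb$, and every integer $r\geq1$,
\begin{equation}\label{eq:two-point}
  \sum_{u:\,\dist_G(u,v)\geq r}\DTV\big(\mu_u^{v\ca},\mu_u^{v\cb}\big)\leq\chi\,\kappa^{r-1}.
\end{equation}
Consequently, for all functions $\phi_v:[q]\to\mathbb{R}$,
\begin{equation}\label{eq:variance}
  \Var_\mu\Big[\sum_{v}\phi_v(\sigma_v)\Big]\leq(1+\chi)\sum_v\Var_\mu\big[\phi_v(\sigma_v)\big].
\end{equation}
\end{theorem}

The regular tree again attains \eqref{eq:two-point}, so neither the condition $q>(1-\beta)\Delta$ nor the constants can be improved.

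\subsection{General boundary conditions and the hard-core model}

The preceding theorems follow from an estimate in which any set of vertices may be pinned.

\begin{theorem}\label{thm:general}
Under the hypotheses of Theorem~\ref{thm:potts}, let $\tau$ be a feasible pinning of a set $S\subseteq V$, and obtain $\tau'$ from $\tau$ by exchanging two colors $\ca,\cb$. Let $\partial$ be the number of edges that join $V\setminus S$ to a vertex pinned to $\ca$ or $\cb$. There is a coupling of $\mu^\tau$ and $\mu^{\tau'}$ in which, for every $r\geq1$, the expected number of disagreements at distance at least $r$ from $S$ is at most
\[
  \frac{(1-\beta)\,\partial}{q-(1-\beta)\Delta}\,\kappa^{r-1}.
\]
\end{theorem}

The dependence on the boundary is only linear. This rules out spontaneous symmetry breaking on graphs that do not grow too fast.

\begin{corollary}\label{cor:gibbs}
Let $G$ be an infinite connected graph of maximum degree at most $\Delta$, and let $q\geq2$ satisfy $q>(1-\beta)\Delta$. Suppose that the balls $B_R$ around some vertex satisfy $|B_R|\kappa^R\to0$. Then every Gibbs measure of the Potts model on $G$ is invariant under all permutations of the colors and satisfies \eqref{eq:two-point}.
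\end{corollary}

The growth condition holds on every periodic lattice. For example, no Gibbs measure for proper $q$-colorings of $\mathbb{Z}^d$ breaks the color symmetry when $q\geq2d+1$, in any dimension.

For a single color class the method also gives rapid mixing. The hard-core model with fugacities $\lambda=(\lambda_v)_{v\in V}$, where $\lambda_v>0$, gives each independent set $I$ probability proportional to $\prod_{v\in I}\lambda_v$. A step of its Glauber dynamics resamples the state of a uniformly chosen vertex conditionally on all other vertices. We write $N[v]$ for the closed neighborhood of $v$.

\begin{theorem}[Hard-Core Model]\label{thm:hardcore}
Let $0<\delta<1$, and let $\mu$ be a hard-core model on an arbitrary $n$-vertex graph. Suppose that
\begin{equation}\label{eq:density}
  \sum_{u\in N[v]}\mu(u\in I)\leq1-\delta\qquad\text{for every vertex }v .
\end{equation}
Then the Glauber dynamics for $\mu$ has spectral gap $\Omega_\delta(1/n)$.
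\end{theorem}

\begin{remark}
Condition \eqref{eq:density} concerns only the unpinned measure. It holds if every vertex is occupied with probability at most $(1-\delta)/(\Delta+1)$. This is asymptotically the tree threshold, since uniqueness on the $\Delta$-regular tree ends at occupation probability $1/\Delta$. On graphs with many triangles, \eqref{eq:density} can hold far above the fugacity threshold $(\mathrm{e}+o(1))/\Delta$ of Weitz \cite{Wei06}. On a clique, for instance, it allows fugacity $(1-\delta)/(\delta(\Delta+1))$.
\end{remark}

\subsection{Technical overview}

We outline the proof of Theorem~\ref{thm:main}, taking $\{\ca,\cb\}=\{1,2\}$. It has a part that involves only three colors and no degree bound, and a counting part in which $q$ and $\Delta$ enter.

\paragraph{An inequality for three colors.}
Let $e_\cc$ be the number of edges between the chain $K$ and the vertices of color $\cc$. We show that
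\begin{equation}\label{eq:overview}
  \E|K|-1\leq\E\,e_3 .
\end{equation}
After conditioning on the other color classes, this is a statement about uniform $3$-colorings of an arbitrary graph.

Explore $K$ one vertex at a time. A neighbor $w$ of a vertex of color $2$ either has color $1$ and joins $K$, or has color $3$ and contributes to $e_3$. On a tree, flipping the $\{1,3\}$-chain of $w$ shows that the two outcomes are equally likely, and \eqref{eq:overview} is an equality. In a general graph, this chain may return to the explored region. The flip is then unavailable, and $w$ can be strongly biased toward joining $K$.

We do not estimate how often this happens. The flip is available exactly at the first explored vertex of each $\{1,3\}$-chain or $\{2,3\}$-chain that avoids $v$. We count these chains, using the fact that a graph has at least as many edges as vertices minus components. The count leaves an error term that records how the neighbors of $K$ are connected to each other outside $K$. A second symmetry, which exchanges colors $1$ and $2$ everywhere outside $K$, shows that this error has the favorable sign in expectation.

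\paragraph{From three colors to $q$ colors.}
The chain $K$ is connected, so it contains at least $|K|-1$ edges, each of which uses two of its at most $\Delta|K|$ edge ends. Applying \eqref{eq:overview} to each of the $q-2$ other colors gives
\[
  \Delta\,\E|K|\geq2\,(\E|K|-1)+\sum_{\cc\geq3}\E\,e_\cc\geq q\,(\E|K|-1),
\]
which is the first bound in Theorem~\ref{thm:main}. The inequality \eqref{eq:overview} has a version with pinned vertices. Applying it after each layer of a breadth-first search gives the exponential decay.

For the hard-core model, three independent samples play the role of the three colors. The third is drawn from the unpinned measure, which is why \eqref{eq:density} controls all pinnings at once.

\subsection{Prior work}

\paragraph{Colorings of general graphs.}
Coupling proofs of rapid mixing and of uniqueness began at $q>2\Delta$ \cite{Jer95,SS97}. Flips of small Kempe chains lowered the ratio to $11/6$ and below \cite{Vig00,CDMPP19,CV25}. Spectral methods have recently given further progress \cite{LO26,Yan26}. In particular, Yang's spectral gap implies a variance bound of the form \eqref{eq:variance} for $q\geq(1+1/\mathrm{e}+\delta)\Delta$ and large $\Delta$. We know of no earlier bound of this kind on all graphs near $q=\Delta$.

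\paragraph{Colorings of restricted graphs.}
Strong spatial mixing holds on triangle-free graphs with about $1.763\Delta$ colors \cite{GMP05}. Rapid mixing is known with $\Delta+3$ colors when the girth is large in terms of $\Delta$ \cite{CLMM23}, with $(1+\delta)\Delta$ colors for large $\Delta$ and constant girth \cite{JMV26,CL26}, and with $\Delta+5$ colors on line graphs \cite{Haq26}. On $\mathbb{Z}^d$, Koteck\'y, Sokal and Swart \cite{KSS14} suggested that order may persist up to about $2d$ colors. Corollary~\ref{cor:gibbs} shows that color symmetry cannot be broken beyond that point. See \cite{PS23} for the ordered regime.

\paragraph{The antiferromagnetic Potts model.}
The curve $q=(1-\beta)\Delta$ is where the symmetric solution on the tree loses stability; see \cite{WXY26} for the exact uniqueness region. Approximate counting is hard below this curve for even $q$ \cite{GSV15}. Chen and Liu \cite{CL26} prove a spectral gap for $q\geq(1+\delta)(1-\beta)\Delta$ when the girth is at least $5$ and $\Delta$ is large.

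\paragraph{Cluster representations.}
The relation between Kempe chains and correlations is classical. We use the random-subgraph representation that underlies the algorithm of Wang, Swendsen and Koteck\'y \cite{WSK90}; see also \cite{ES88,FS99}. Efthymiou \cite{Eft16} used small Kempe chains to sample colorings of $G(n,d/n)$ with $(1+\delta)d$ colors, and this is the closest precedent for Theorem~\ref{thm:main} that we know. Exchanging a disagreement cluster between two independent samples is due to van den Berg \cite{vdB93}. The link between a single color class and a hard-core model is central to \cite{Yan26}. The new ingredient here is the three-color inequality, Theorem~\ref{thm:three}.

\subsection{Discussion of the remaining obstruction}

The conjecture that Glauber dynamics mixes rapidly for $q\geq\Delta+2$ remains open. Inequality \eqref{eq:variance} is spectral independence \cite{ALO20} for the unpinned measure, whereas the known local-to-global theorems, such as \cite{CLV21}, need it under every pinning. Our estimates on Kempe chains do hold under every pinning. However, they bound influences only between colors that the pinning treats symmetrically, and a general pinning leaves no such pair. For the same reason, Corollary~\ref{cor:gibbs} does not assert that the Gibbs measure is unique. This difficulty is absent for the hard-core model, where a second independent sample always supplies the symmetric partner.

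\section{Preliminaries}

\subsection{Notation}

Graphs are simple, and they are finite except in Corollary~\ref{cor:gibbs}. We write $N(v)$ for the set of neighbors of $v$ and $N[v]=N(v)\cup\{v\}$. A \emph{pinning} is an assignment $\tau$ of spins to a set $S\subseteq V$. It is \emph{feasible} if it has positive probability, and $\mu^\tau$ is then the conditional measure. Vertices of $S$ are \emph{pinned}. An edge is \emph{live} if at least one of its ends is unpinned. We write $\DTV$ for total variation distance and put
\[
  \vartheta:=1-\beta .
\]

\subsection{Kempe chains at positive temperature}\label{sec:representation}

Fix a feasible pinning $\tau$ on $S$. Define a probability measure $\PP^\tau$ on pairs $(\sigma,\omega)$, where $\sigma\in[q]^V$ extends $\tau$ and $\omega\subseteq E$, by
\[
  \PP^\tau(\sigma,\omega)\propto\beta^{|E\setminus\omega|}\,\vartheta^{|\omega|}\prod_{uv\in\omega}\one[\sigma_u\neq\sigma_v].
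\]
Edges in $\omega$ are \emph{open}, and the others are \emph{closed}. When $\beta=0$, all edges are open. An $\{\ca,\cb\}$-\emph{chain} is a connected component of the subgraph of $(V,\omega)$ induced by the vertices colored $\ca$ or $\cb$. The following properties are immediate from the product form of $\PP^\tau$.

\begin{fact}\label{fact:representation}
The following hold.
\begin{enumerate}
\item The law of $\sigma$ is $\mu^\tau$. Given $\omega$, the coloring $\sigma$ is uniform among the proper colorings of $(V,\omega)$ that extend $\tau$.
\item Exchanging $\ca$ and $\cb$ on a union of $\{\ca,\cb\}$-chains preserves the weight of $(\sigma,\omega)$ and the collection of $\{\ca,\cb\}$-chains.
\item Condition on the colors of further vertices and on the states of a set $F$ of edges, such that both ends of every open edge of $F$ have a known color. The conditional law is the same model on $(V,E\setminus F)$, with all vertices of known color pinned.
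\end{enumerate}
\end{fact}

\begin{definition}\label{def:sources}
Fix distinct colors $\ca,\cb$. A \emph{source} is a vertex pinned to $\ca$ or $\cb$. Let $K$ be the union of the $\{\ca,\cb\}$-chains that contain a source, and let $K^\circ:=K\setminus S$. Let $K_j$ be the set of vertices of $K$ whose distance from the sources, along open edges inside $K$, equals $j$. Let $\partial$ be the number of edges of $G$ that join a source to an unpinned vertex.
\end{definition}

\subsection{Spectral independence and the spectral gap}

This subsection is needed only for Theorem~\ref{thm:hardcore}. A pinning of the hard-core model leaves the hard-core model $\mu_U$ on an induced subgraph $G[U]$. We call $\mu$ \emph{$\eta$-spectrally independent} if, for every $U\subseteq V$, the matrix with zero diagonal and off-diagonal entries
\[
  \Psi_U(v,u):=\big|\mu_U(u\in I\mid v\in I)-\mu_U(u\in I\mid v\notin I)\big|,\qquad u,v\in U,
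\]
has spectral radius at most $\eta$. We use the boosting theorem of Chen, Feng, Yin and Zhang, specialized to the hard-core model.

\begin{theorem}[\cite{CFYZ21}]\label{thm:boosting}
For every $\eta>0$ and $0<\theta<1$ there is $c(\eta,\theta)>0$ with the following property. Suppose that the hard-core model with fugacities $\lambda'$ is $\eta$-spectrally independent whenever $0<\lambda'_v\leq\lambda_v$ for all $v$. Suppose also that, at fugacities $\theta\lambda$, Glauber dynamics has spectral gap at least $\gamma$ under every feasible pinning. Then, at fugacities $\lambda$, Glauber dynamics has spectral gap at least $c(\eta,\theta)\gamma$.
\end{theorem}

\section{A three-color inequality}\label{sec:three}

Let $H$ be any finite graph. Pin a set $S$ of its vertices to colors in $\{1,2,3\}$ so that a proper extension exists, and let $\sigma$ be a uniformly random proper $3$-coloring extending the pinning. As in Definition~\ref{def:sources}, let $K$ be the union of the $\{1,2\}$-Kempe chains that meet $S$, and let $K^\circ=K\setminus S$. Every neighbor of $K$ outside $K$ has color $3$. Let $e_3$ be the number of live edges that join $K$ to a vertex of color $3$.

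\begin{theorem}\label{thm:three}
$\E|K^\circ|\leq\E\,e_3$.
\end{theorem}

We first describe an exploration of $K$. Call a vertex \emph{known} if it is pinned or has already been queried. As long as some unknown vertex $w$ has a known neighbor of color $1$ or $2$, choose such a pair by a fixed deterministic rule and \emph{query} $w$, that is, reveal $\sigma_w$. The chosen neighbor is the \emph{parent} of $w$. When the process stops, the set of queried vertices is $K^\circ\cup N$, where $N$ is the set of unpinned vertices of color $3$ adjacent to $K$.

\begin{definition}
Let $i\in\{1,2\}$, and let $H_i$ be the subgraph of $H$ induced by the vertices colored $i$ or $3$.
\begin{itemize}
\item A queried vertex has \emph{type $i$} if its parent has color $3-i$. Its own color is then $i$ or $3$.
\item A vertex of type $i$ is \emph{fresh} if its component in $H_i$ contains no vertex that was known before it was queried. Let $F_i$ and $F_i'$ be the numbers of fresh vertices of type $i$ that have color $i$ and color $3$, respectively.
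\item An \emph{$i$-piece} is a component of $H_i-K$ that meets $N$ and does not meet $S$. Its \emph{type} is the type of its first queried vertex. Let $P_i$ be the number of $i$-pieces, and let $P_{i,j}$ be the number of those that have type $j$.
\end{itemize}
\end{definition}

The proof combines two symmetries with one deterministic count.

\begin{lemma}\label{lem:fresh}
$\E F_i=\E F_i'$ for $i\in\{1,2\}$.
\end{lemma}

\begin{proof}
Fix $t$ and condition on the answers to the first $t-1$ queries. They determine whether there is a $t$-th query, and if so, the queried vertex $w$ and its type. Suppose that this type is $i$. The conditional law of $\sigma$ is uniform on the proper extensions of the known colors.

On the event that $w$ is fresh, exchange colors $i$ and $3$ on the component of $w$ in $H_i$. This changes no known color and leaves $H_i$ unchanged. It is therefore an involution of that event, and it switches $\sigma_w$ between $i$ and $3$. Hence $w$ is as likely to be fresh with color $i$ as to be fresh with color $3$. Average over the history and sum over $t$.
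\end{proof}

\begin{lemma}\label{lem:pieces}
$\E[F_1'+F_2']\leq\E P_1=\E P_2$.
\end{lemma}

\begin{proof}
Let $w$ be a fresh vertex of type $i$ and color $3$. Then $w\in N$. Its component in $H_i-K$ contains no pinned vertex and no vertex queried before $w$. So this component is an $i$-piece whose first queried vertex is $w$. Therefore
\[
  F_i'\leq P_{i,i}.
\]

Now exchange colors $1$ and $2$ on all vertices outside $K$. The coloring stays proper, because all neighbors of $K$ outside $K$ have color $3$. It still extends the pinning, because all pinned vertices outside $K$ have color $3$. No queried vertex changes color, so the exploration, the set $K$ and all types are unchanged. The map is thus a measure-preserving involution. It turns each $1$-piece into a $2$-piece with the same vertex set and the same type, and conversely. Hence $\E P_{1,j}=\E P_{2,j}$ for $j\in\{1,2\}$. In particular $\E P_1=\E P_2$, and
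\[
  \E[F_1'+F_2']\leq\E[P_{1,1}+P_{2,2}]=\E[P_{1,1}+P_{1,2}]=\E P_1 .\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:count}
Every coloring satisfies
\[
  e_3\geq|K^\circ|+P_1+P_2-(F_1+F_1')-(F_2+F_2').
\]
\end{lemma}

\begin{proof}
Fix $i\in\{1,2\}$. Let $k_i$ be the number of vertices of color $i$ in $K^\circ$. Let $m_i$ be the number of live edges that join a vertex of color $i$ in $K$ to a vertex of color $3$. Since $k_1+k_2=|K^\circ|$ and $m_1+m_2=e_3$, it suffices to prove
\begin{equation}\label{eq:count}
  m_i\geq k_i+P_i-(F_i+F_i').
\end{equation}

Call a component of $H_i$ \emph{loose} if it contains a queried vertex and no pinned vertex. Let $w$ be the first queried vertex of a loose component. The parent of $w$ cannot have color $i$, since it would then lie in the same component and be known before $w$. So $w$ has type $i$, and it is fresh. Distinct loose components give distinct vertices $w$. Hence there are at most $F_i+F_i'$ loose components.

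Form a multigraph $\Gamma$ from $H_i$ in three steps.
\begin{enumerate}
\item Contract each $i$-piece to a single node.
\item Merge the vertices pinned to $i$ and all components of $H_i-K$ that meet $S$ into a single node $\rho$. If there is nothing to merge, let $\rho$ be a new isolated node.
\item Delete the other components of $H_i-K$. These meet neither $N$ nor $S$, so they have no edge to $K$.
\end{enumerate}
The nodes of $\Gamma$ are $\rho$, the $P_i$ pieces, and the $k_i$ vertices of color $i$ in $K^\circ$. Every edge of $\Gamma$ that is not a loop joins a vertex of color $i$ in $K$ to a vertex of color $3$. It is also live, because all pinned vertices of $H_i$ were merged into $\rho$. So $\Gamma$ has at most $m_i$ edges that are not loops.

Each component of $\Gamma$ that does not contain $\rho$ is the image of a loose component of $H_i$. Thus $\Gamma$ has at most $1+F_i+F_i'$ components. In any multigraph, the number of edges that are not loops is at least the number of nodes minus the number of components. This gives \eqref{eq:count}.
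\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:three}]
Take expectations in Lemma~\ref{lem:count}, and apply Lemma~\ref{lem:fresh} and then Lemma~\ref{lem:pieces}:
\[
  \E\,e_3\geq\E|K^\circ|+\E P_1+\E P_2-2\,\E[F_1'+F_2']\geq\E|K^\circ| .\qedhere
\]
\end{proof}

\section{Subcriticality under arbitrary pinnings}\label{sec:subcritical}

Throughout this section, $G$ has maximum degree at most $\Delta$ and $q>\vartheta\Delta$. We fix a feasible pinning $\tau$ and distinct colors $\ca,\cb$. Expectations are taken under $\PP^\tau$, and the notation is that of Definition~\ref{def:sources}. The main result of this section is the following.

\begin{proposition}\label{prop:decay}
For every integer $r\geq1$,
\[
  \E\sum_{j\geq r}|K_j|\leq\frac{\vartheta\,\partial}{q-\vartheta\Delta}\,\kappa^{r-1}.
\]
\end{proposition}

We prove the case $r=1$ in Section~\ref{sec:size} and iterate it in Section~\ref{sec:layers}.

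\subsection{Bound for the expected size}\label{sec:size}

For an edge $e$, let $h_e\in\{0,1,2\}$ be the number of its ends that lie in $K$. The next lemma is needed only at positive temperature, since it is an identity when $\beta=0$.

\begin{lemma}\label{lem:edge}
Every edge $e$ satisfies $\E\big[h_e\one[e\in\omega]\big]\leq\vartheta\,\E[h_e]$.
\end{lemma}

\begin{proof}
Write $e=uv$ and fix $\omega'\subseteq E\setminus\{e\}$. Let $\Omega$ be the set of proper colorings of $(V,\omega')$ that extend $\tau$. For $\sigma\in\Omega$, let $h^0(\sigma)$ be the value of $h_e$ when $\omega=\omega'$. If $\sigma_u\neq\sigma_v$, let $h^1(\sigma)$ be its value when $\omega=\omega'\cup\{e\}$. Put
\[
  A:=\sum_{\sigma\in\Omega:\ \sigma_u\neq\sigma_v}h^1(\sigma),
  \qquad
  B:=\sum_{\sigma\in\Omega}h^0(\sigma).
\]
Up to a common nonnegative factor, the event $\omega\setminus\{e\}=\omega'$ contributes $\vartheta A$ to the left-hand side and $\vartheta(\vartheta A+\beta B)$ to the right-hand side. Since $\vartheta+\beta=1$, it suffices to show $A\leq B$.

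Opening $e$ changes $h_e$ only if $\{\sigma_u,\sigma_v\}=\{\ca,\cb\}$ and exactly one end of $e$ lies in $K$ when $e$ is closed. In that case $h^1(\sigma)=2$ and $h^0(\sigma)=1$. The chain of the other end in $(V,\omega')$ then contains no pinned vertex. Exchanging $\ca$ and $\cb$ on this chain gives a coloring $\sigma^*\in\Omega$ with $\sigma^*_u=\sigma^*_v$ and $h^0(\sigma^*)=1$. Such a coloring contributes $1$ to $B$ and nothing to $A$. The map $\sigma\mapsto\sigma^*$ is injective, because repeating the exchange recovers $\sigma$. Hence $A\leq B$.
\end{proof}

\begin{lemma}\label{lem:size}
$(q-\vartheta\Delta)\,\E|K^\circ|\leq\vartheta\,\partial$.
\end{lemma}

\begin{proof}
Let $e_{\mathrm{in}}$ be the number of open live edges with both ends in $K$. For $\cc\notin\{\ca,\cb\}$, let $e_\cc$ be the number of open live edges that join $K$ to a vertex of color $\cc$. If an open edge has exactly one end in $K$, its other end is colored neither $\ca$ nor $\cb$. Therefore
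\begin{equation}\label{eq:ends}
  \sum_{e\text{ live}}h_e\one[e\in\omega]=2e_{\mathrm{in}}+\sum_{\cc\notin\{\ca,\cb\}}e_\cc .
\end{equation}
Every vertex of $K_j$ with $j\geq1$ has an open edge to $K_{j-1}$, so $e_{\mathrm{in}}\geq|K^\circ|$.

Fix $\cc\notin\{\ca,\cb\}$. Condition on $\omega$, on the set $W$ of vertices colored $\ca$, $\cb$ or $\cc$, and on the colors outside $W$. By Fact~\ref{fact:representation}, $\sigma$ restricted to $W$ is then a uniform proper $3$-coloring of the open subgraph on $W$, subject to the pinning on $S\cap W$. Both $K$ and $e_\cc$ are determined inside this subgraph. Theorem~\ref{thm:three} applies, and averaging gives $\E\,e_\cc\geq\E|K^\circ|$.

So the expectation of \eqref{eq:ends} is at least $q\,\E|K^\circ|$. On the other hand, counting edge ends at $K^\circ$ and at the sources gives
\[
  \sum_{e\text{ live}}h_e\leq\Delta|K^\circ|+\partial .
\]
Lemma~\ref{lem:edge} now yields $q\,\E|K^\circ|\leq\vartheta\big(\Delta\,\E|K^\circ|+\partial\big)$.
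\end{proof}

\subsection{Proof of Proposition~\ref{prop:decay}}\label{sec:layers}

\begin{proof}
Put $T_r:=\E\sum_{j\geq r}|K_j|$. Lemma~\ref{lem:size} is the required bound on $T_1$.

Reveal the configuration in rounds $j=0,1,2,\ldots$. In round $j$, reveal the states of all edges incident to $K_j$ and the colors at the ends of those that are open. This determines $K_{j+1}$.

Fix $r\geq1$ and condition on rounds $0,\ldots,r-1$. By Fact~\ref{fact:representation}, the remaining randomness follows the same model, with the revealed edges deleted and the revealed vertices pinned. The sources of this model are the vertices of $K_0\cup\cdots\cup K_r$. Those in $K_j$ with $j<r$ have no remaining edges, and those in $K_r$ have at most $\Delta-1$ remaining edges each. The unpinned vertices in the chains of these sources are exactly the vertices of $\bigcup_{j>r}K_j$. Applying Lemma~\ref{lem:size} to the conditional model and averaging, we get
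\[
  (q-\vartheta\Delta)\,T_{r+1}\leq\vartheta(\Delta-1)\,\E|K_r|=\vartheta(\Delta-1)\,(T_r-T_{r+1}).
\]
This rearranges to $(q-\vartheta)\,T_{r+1}\leq\vartheta(\Delta-1)\,T_r$, which is $T_{r+1}\leq\kappa T_r$.
\end{proof}

\subsection{Chains that avoid the pinning}

A chain that contains no pinned vertex obeys a bound that does not depend on the size of the pinning. For an unpinned vertex $v$, let $C_v$ be the $\{\ca,\cb\}$-chain of $v$ if $\sigma_v\in\{\ca,\cb\}$ and $v\notin K$. Otherwise let $C_v=\varnothing$.

\begin{proposition}\label{prop:free}
For every unpinned vertex $v$ and every integer $r\geq1$,
\[
  \E\big|\{u\in C_v:\dist_G(u,v)\geq r\}\big|\leq\PP^\tau\big(\sigma_v\in\{\ca,\cb\}\big)\,\chi\,\kappa^{r-1}.
\]
\end{proposition}

\begin{proof}
Run the rounds of Section~\ref{sec:layers} until $K$ is exhausted. In the conditional model, no source has a remaining edge. If $v$ has been revealed, then it lies in $K$ or has a color outside $\{\ca,\cb\}$, and $C_v=\varnothing$.

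Otherwise, reveal $\sigma_v$ as well. If $\sigma_v\in\{\ca,\cb\}$, then $v$ is the only source that can have a remaining edge, so the conditional model has $\partial\leq\Delta$. The chain of $v$ in this model is $C_v$, because every deleted edge has an end in $K$. Apply Proposition~\ref{prop:decay} and average.
\end{proof}

\section{Application to colorings and the antiferromagnetic Potts model}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
Draw $(\sigma,\omega)$ from $\PP^\tau$, and obtain $\sigma'$ by exchanging $\ca$ and $\cb$ on $K$. By Fact~\ref{fact:representation}, the map $(\sigma,\omega)\mapsto(\sigma',\omega)$ is a weight-preserving bijection from the configurations extending $\tau$ to those extending $\tau'$. So $\sigma'$ has law $\mu^{\tau'}$. The two colorings differ exactly on $K$. A vertex of $K$ at distance at least $r$ from $S$ lies in $K_j$ for some $j\geq r$, so Proposition~\ref{prop:decay} gives the bound.
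\end{proof}

Suppose that a measure $\nu$ on colorings is invariant under permutations of the colors. Then for all vertices $u,v$ there is a real number $t_{uv}=t_{vu}$ such that
\begin{equation}\label{eq:t}
  \nu(\sigma_u=\cc\mid\sigma_v=\ca)=t_{uv}\one[\cc=\ca]+\frac{1-t_{uv}}{q}\qquad\text{for all }\ca,\cc .
\end{equation}
In particular, $\DTV(\nu_u^{v\ca},\nu_u^{v\cb})=|t_{uv}|$ when $\ca\neq\cb$.

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:potts}]
Pin only the vertex $v$, to the color $\ca$. Then $\partial\leq\Delta$. The coupling above shows that $\DTV(\mu_u^{v\ca},\mu_u^{v\cb})\leq\PP^\tau(u\in K)$ for every $u$. Summing over $u$ and applying Proposition~\ref{prop:decay} proves \eqref{eq:two-point}.

When $\beta=0$, the set $K$ is the Kempe chain of $v$, and $K_j$ is the set of its vertices with $\dist_K(u,v)=j$. The same two estimates then give the last display of Theorem~\ref{thm:main}. Its case $r=1$ gives $\E|K|\leq1+\Delta/(q-\Delta)=q/(q-\Delta)$.

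It remains to prove \eqref{eq:variance}. Each $\sigma_v$ is uniform on $[q]$, and \eqref{eq:t} gives
\[
  \big|\Cov_\mu[\phi_u(\sigma_u),\phi_v(\sigma_v)]\big|
  =|t_{uv}|\,\big|\Cov_\mu[\phi_u(\sigma_v),\phi_v(\sigma_v)]\big|
  \leq\frac{|t_{uv}|}{2}\Big(\Var_\mu[\phi_u(\sigma_u)]+\Var_\mu[\phi_v(\sigma_v)]\Big).
\]
By \eqref{eq:two-point} with $r=1$, we have $\sum_u|t_{uv}|\leq1+\chi$ for every $v$. Sum over $u$ and $v$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:gibbs}]
Let $\nu$ be a Gibbs measure. Fix distinct colors $\ca,\cb$ and a finite set $A\subseteq B_{R_0}$, and let $R>R_0$. Conditioned on the colors outside $B_R$, the measure $\nu$ restricts to $\mu^\tau$ on the finite graph $G[B_{R+1}]$, where $\tau$ is a pinning of $B_{R+1}\setminus B_R$. Here $\partial\leq\Delta|B_R|$. Proposition~\ref{prop:decay} gives, uniformly in $\tau$,
\[
  \PP^\tau(K\cap A\neq\varnothing)\leq\varepsilon_R:=\chi\,|B_R|\,\kappa^{R-R_0},
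\]
and $\varepsilon_R\to0$ as $R\to\infty$.

Exchanging $\ca$ and $\cb$ outside $K$ preserves $\PP^\tau$. So the law of $\sigma_A$ is within total variation distance $\varepsilon_R$ of its image under this transposition. Average over $\tau$ and let $R\to\infty$. Since $A$ is arbitrary and transpositions generate all permutations, $\nu$ is invariant under permutations of the colors.

Now put $s_u:=\one[\sigma_u=\ca]-\one[\sigma_u=\cb]$. By \eqref{eq:t}, we have $\E_\nu[s_us_v]=2t_{uv}/q$. Suppose that $u,v\in A$. On the event that $C_v$ is nonempty and does not contain $u$, exchanging the two colors on $C_v$ reverses the sign of $s_us_v$. Hence
\[
  \big|\E_{\mu^\tau}[s_us_v]\big|\leq\PP^\tau(u\in C_v)+\PP^\tau(v\in K).
\]
Sum over the vertices $u\in A$ at distance at least $r$ from $v$, apply Proposition~\ref{prop:free}, and average over $\tau$. Since $\nu(\sigma_v\in\{\ca,\cb\})=2/q$, we obtain
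\[
  \frac2q\sum_{u\in A:\ \dist_G(u,v)\geq r}|t_{uv}|\leq\frac2q\,\chi\,\kappa^{r-1}+|A|\,\varepsilon_R .
\]
Let $R\to\infty$, and then let $A$ increase to $V$.
\end{proof}

\section{Application to the hard-core model}

In this section we prove Theorem~\ref{thm:hardcore}. The main step turns \eqref{eq:density} into a coupling under every pinning.

\begin{proposition}\label{prop:hardcore}
Suppose that $\mu$ satisfies \eqref{eq:density}. For every $U\subseteq V$ and $v\in U$, there is a coupling of $\mu_U(\,\cdot\mid v\in I)$ and $\mu_U(\,\cdot\mid v\notin I)$ whose expected Hamming distance is at most $1/\delta$.
\end{proposition}

\begin{proof}
Draw three independent random sets
\[
  I_1\sim\mu_U(\,\cdot\mid v\in I),\qquad I_2\sim\mu_U(\,\cdot\mid v\notin I),\qquad I_3\sim\mu .
\]
Let $D$ be the component of $v$ in $G[I_1\triangle I_2]$. The map $(I_1,I_2)\mapsto(I_1\triangle D,I_2\triangle D)$ is a weight-preserving bijection from the pairs of independent sets with $v\in I_1\setminus I_2$ to those with $v\in I_2\setminus I_1$. So $I_1\triangle D$ has law $\mu_U(\,\cdot\mid v\notin I)$, and it suffices to show $\E|D|\leq1/\delta$.

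Let $n_u$ be the number of indices $i$ with $u\in I_i$. Form a graph $H$ with $n_u$ copies of each vertex $u$, in which two distinct copies are adjacent when their originals are equal or adjacent in $G$. Assign the labels $\{i:u\in I_i\}$ to the copies of $u$ in uniformly random order. This gives a proper $3$-coloring of $H$.

Every labeled outcome has probability proportional to $\prod_u\lambda_u^{n_u}/n_u!$, which depends only on the numbers $n_u$. Condition on these numbers and on the labels of the copies of $v$. The labeling is then uniform among the proper $3$-colorings of $H$ in which the copies of $v$ have their given labels and all copies of vertices outside $U$ have label $3$. This is the setting of Section~\ref{sec:three}. The only vertex pinned to $1$ or $2$ is the copy of $v$ with label $1$.

A vertex of $I_1\cap I_2$ has no neighbor in $I_1\cup I_2$. Hence $K$ consists of exactly one copy of each vertex of $D$, and $|K^\circ|=|D|-1$. Also $e_3\leq\sum_{u\in D}|I_3\cap N[u]|$. Apply Theorem~\ref{thm:three} and average. Since $I_3$ is independent of $D$, condition \eqref{eq:density} gives
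\[
  \E|D|-1\leq\E\sum_{u\in D}|I_3\cap N[u]|\leq(1-\delta)\,\E|D| .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:hardcore}]
We verify the two hypotheses of Theorem~\ref{thm:boosting}, with $\eta=1/\delta$ and $\theta=\delta/2$.

Let $0<\lambda'_u\leq\lambda_u$ for all $u$. Replace each vertex $u$ by two adjacent copies with fugacities $\lambda'_u$ and $\lambda_u-\lambda'_u$, omitting the second copy if its fugacity is zero. Join all copies of adjacent vertices. At most one copy of each vertex is occupied, and the resulting hard-core model projects to $\mu$. It therefore satisfies \eqref{eq:density}. The first copies induce $G$ with fugacities $\lambda'$. By Proposition~\ref{prop:hardcore}, every matrix $\Psi_U$ of the model with fugacities $\lambda'$ has row sums at most $1/\delta$. So this model is $(1/\delta)$-spectrally independent.

Next, \eqref{eq:density} and a union bound give
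\[
  \mu(u\in I)=\lambda_u\,\mu\big(I\cap N[u]=\varnothing\big)\geq\delta\lambda_u .
\]
Hence $\sum_{u\in N(v)}\theta\lambda_u\leq\theta/\delta=1/2$ for every $v$. Consider Glauber dynamics at fugacities $\theta\lambda$ under any pinning, started from two independent sets that differ only at $v$. Couple the two updates optimally. An update at $v$ removes the disagreement. An update at a neighbor $u$ creates a new one with probability at most $\theta\lambda_u$, and other updates create none. The expected Hamming distance after one step is thus at most $1-1/(2n)$. By path coupling and \cite[Theorem~13.1]{LP17}, the spectral gap is at least $1/(2n)$.

Theorem~\ref{thm:boosting} now shows that the Glauber dynamics for $\mu$ has spectral gap at least $c(1/\delta,\delta/2)/(2n)$.
\end{proof}

\begingroup
\footnotesize
\raggedright
\endgroup

\end{document}
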